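\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{theorem}

\def\KK{{\mathbb K}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\Aff{{\mathbb A}}
\def\GG{{\mathbb G}}
\def\K{{\mathcal K}}
\def\OO{{\mathcal O}}
\def\Spec{{\rm Spec}}
\def\cone{{\rm cone}}
\def\ord{{\rm ord}}

\title[Del Pezzo degenerations in arbitrary characteristic]
{Del Pezzo degenerations of Picard number one \\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the classification of log terminal degenerations of the
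projective plane by Markov triples, due to Manetti and Hacking--Prokhorov
over the complex numbers, holds over every discrete valuation ring.
More generally, we classify in all characteristics the log terminal
degenerations of Picard number one of del Pezzo surfaces of degree at
least four.
\end{abstract}

\maketitle

\section{Introduction}

We determine the log terminal degenerations of the projective plane in
positive and mixed characteristic and, more generally, those of Picard
number one of the del Pezzo surfaces of degree at least four.
Throughout, $\KK$ is an algebraically closed field of arbitrary
characteristic and $V$ is a discrete valuation ring with residue
field~$\KK$.

The answer is governed by the following toric surfaces $Z$ of Picard
number one and degree $a = \K_Z^2$, where $(k_0,k_1,k_2)$ runs through
the positive integral solutions of the equation in the last column:

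\medskip

\begin{center}
\begin{tabular}{c|l|l}
$a$ & $Z$ & Markov type equation
\\ \hline
&& \\[-9pt]
$9$ & $\PP(k_0^2,k_1^2,k_2^2)$ & $k_0^2+k_1^2+k_2^2 = 3k_0k_1k_2$
\\[2pt]
$8$ & $\PP(k_0^2,k_1^2,2k_2^2)$ & $k_0^2+k_1^2+2k_2^2 = 4k_0k_1k_2$
\\[2pt]
$6$ & $\PP(k_0^2,2k_1^2,3k_2^2)$ & $k_0^2+2k_1^2+3k_2^2 = 6k_0k_1k_2$
\\[2pt]
$5$ & $\PP(k_0^2,k_1^2,5k_2^2)$ & $k_0^2+k_1^2+5k_2^2 = 5k_0k_1k_2$
\\[2pt]
$4$ & $\PP(k_0^2,k_1^2,2k_2^2)/\mu_2$ & $k_0^2+k_1^2+2k_2^2 = 4k_0k_1k_2$
\end{tabular}
\end{center}

\medskip

\noindent
In the last row, the group scheme $\mu_2$ acts with weights $(0,1,1)$.
All these surfaces have at most $T$-singularities. Given a set $J$ of at
most two non-Gorenstein points of~$Z$, Construction~\ref{constr:ZJ}
produces a $\QQ$-Gorenstein deformation $Z_J$ of $Z$ by explicit blow ups
and contractions. It replaces each point of $J$, say of type
$\frac{1}{dl^2}(1,dlb-1)$, by an $A_{d-1}$-singularity and keeps the other
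singularities. We call $Z_J$ a \emph{partial smoothing} of~$Z$; the case
$Z_\emptyset = Z$ is included.

\begin{theorem}
\label{thm:plane}
Let $\mathcal{X}$ be a flat projective $V$-scheme with generic fiber
$\PP^2$ and a normal, log terminal special fiber $X$. Then
$X \cong Z_J$, where
\[
Z \ = \ \PP(k_0^2,k_1^2,k_2^2),
\qquad\qquad
k_0^2+k_1^2+k_2^2 \ = \ 3k_0k_1k_2.
\]
\end{theorem}

By a \emph{del Pezzo degeneration of degree $a$} we mean a normal surface
$X$ which is the special fiber of a flat projective $V$-scheme
$\mathcal{X}$ such that the generic fiber is a smooth del Pezzo surface of
degree $a$ and some positive multiple of its anticanonical class extends
to an ample invertible sheaf on $\mathcal{X}$.

\begin{theorem}
\label{thm:delpezzo}
The log terminal del Pezzo degenerations of Picard number one and degree
$a \ge 4$ are precisely
\begin{enumerate}
\item
the partial smoothings $Z_J$ of the surfaces $Z$ of degree $a$ in the table,
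\item
for $a=4$, the quartic del Pezzo surfaces whose only singularity is a
rational double point of type $D_5$.
\end{enumerate}
Each of these surfaces occurs over $V = \KK[[\tau]]$ and, if $\KK$ has
positive characteristic, also over the ring of Witt vectors of $\KK$.
\end{theorem}

In particular, such a degeneration has at most three singular points, and
there is none of degree seven. The proofs are given in
Section~\ref{sec:proofs} and consist of two steps. First,
Proposition~\ref{prop:cylinder} shows that every del Pezzo degeneration of
degree at least four contains a \emph{cylinder}, that is, a non-empty open
subset of the form $\Aff^1 \times B$. From then on, the only further
information taken from the family is that $\K_X^2 = a$ is an integer.

\begin{theorem}
\label{thm:cylindrical}
Let $X$ be a log del Pezzo surface of Picard number one over $\KK$ which
contains a cylinder. If $a = \K_X^2$ is an integer and $a \ge 4$, then
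$X$ is one of the surfaces listed in Theorem~\ref{thm:delpezzo}.
\end{theorem}

Over the complex numbers, the classifications of
Theorems~\ref{thm:plane} and~\ref{thm:delpezzo} are due to
Manetti~\cite{Ma} and Hacking and Prokhorov~\cite{HaPro}. The use of a
$\PP^1$-fibration on a resolution and the comparison with a toric surface
go back to these papers. Recent work extends their results to rational
singularities~\cite{CaUr,BePaShSt} and to higher Picard
number~\cite{MoZu}, again over the complex numbers. The complex approach
rests on the local theory of smoothings, in particular on Milnor fibers,
and on the orbifold Bogomolov--Miyaoka--Yau inequality. The latter fails
in small characteristic; see Example~\ref{ex:char2}. In characteristic
greater than five, log del Pezzo surfaces of Picard number one lift to
characteristic zero~\cite{La}, but a lift of $X$ does not by itself provide
a lift of a given smoothing. We are not aware of an earlier classification
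in positive or mixed characteristic. Our proof of the necessity of the list
uses none of these tools and treats all characteristics at once.

A bound on the degree is needed: by Example~\ref{ex:char2}, the complex
classification fails for $a=2$ in characteristic two. We do not classify
the degenerations of degree $a \le 3$.

\tableofcontents

\section{Background on singularities and fake weighted projective planes}
\label{sec:background}

A \emph{chain} on a smooth surface is a simple normal crossing divisor
$C_1 + \ldots + C_r$ of smooth rational curves whose dual graph is the path
$C_1, \ldots, C_r$. If it is negative definite, its \emph{determinant} is
$n = \det(-C_i \cdot C_j)$, and $n^-$ denotes the determinant of
$C_2 + \ldots + C_r$; the empty chain has determinant one. The numbers $n$
and $n^-$ are coprime. The chain is \emph{attached} to a further curve $P$
if $P \cdot C_1 = 1$ and $P$ misses the other $C_i$.

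A \emph{platonic fork} consists of a smooth rational curve, its
\emph{center}, and three disjoint chains attached to it whose determinants
form, up to order, one of the triples
\[
(2,2,n), \ n \ge 2, \qquad (2,3,3), \qquad (2,3,4), \qquad (2,3,5).
\]
In any characteristic, a log terminal surface singularity is rational and
$\QQ$-factorial, and the exceptional divisor of its minimal resolution is a
chain or a platonic fork; see~\cite[Sec.~3.3]{Ko}. Conversely, disjoint
negative definite chains on a smooth projective surface can be contracted
to points of a normal projective surface~\cite{Ar}, and these points are
\'etale locally toric~\cite[Sec.~2]{LeNa}.

\begin{lemma}
\label{lem:adjunction}
Let $\Theta$ be a negative definite collection of curves on a smooth
projective surface $S$ and $P \not\in \Theta$ a smooth rational curve.
Assume that the connected components of $\Theta$ meeting $P$ are chains
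attached to $P$, with determinants $n_1, \ldots, n_s$. Then the projection
$\bar P$ of $P$ to the orthogonal complement of $\Theta$ satisfies
\[
\bar P^2 \ = \ P^2 + \sum_{i=1}^s \frac{n_i^-}{n_i},
\qquad\qquad
(\K_S + P) \cdot \bar P
\ = \ -2 + \sum_{i=1}^s \Bigl(1 - \frac{1}{n_i}\Bigr).
\]
\end{lemma}

\begin{proof}
The chains contribute independently. Consider one of them,
$C_1 + \ldots + C_r$, with determinant $n$ and $b_j = -C_j^2$. The
coefficients $c_j$ of the $C_j$ in $\bar P$ satisfy
$b_jc_j = c_{j-1}+c_{j+1}$, where $c_0=1$ and $c_{r+1}=0$. Hence
$c_1 = n^-/n$ and $c_r = 1/n$. The contribution to
$\bar P^2 = P \cdot \bar P$ is $c_1$, and the one to
$(\K_S+P) \cdot \bar P$ is $c_1 + \sum c_j(b_j-2) = 1-c_r$.
\end{proof}

A \emph{fake weighted projective plane} is the toric surface $Z$ of a
complete fan in $\ZZ^2$ with three primitive ray generators
$v_0,v_1,v_2$. Its degree is
\[
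\K_Z^2 \ = \ \frac{(w_0+w_1+w_2)^2}{w_0w_1w_2},
\qquad\qquad
w_i \ := \ \vert \det(v_j; \ j \ne i) \vert.
\]
The fixed point of $\cone(v_i,v_j)$ is \emph{at most $T$-singular} if the
segment $[v_i,v_j]$ has lattice distance $l$ from the origin and lattice
length $dl$ for some integer $d$. Then $l$ is the local Gorenstein index,
and $l=1$ gives an $A_{d-1}$-singularity. The following result of Hausen
and Kir\'aly concerns only fans and thus is independent of the ground field.

\begin{theorem}[{\cite[Thms.~1.1 and~1.2]{HaKi}}]
\label{thm:fwpp}
The fake weighted projective planes of integral degree $a \ge 4$ are
precisely the surfaces in the table of the introduction. All their toric
fixed points are at most $T$-singular.
\end{theorem}

\section{Cylinders in the special fiber}
\label{sec:cylinders}

We transport an action of the additive group from an affine open subset of
the generic fiber to the special fiber. The open subset is the one used by
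Kishimoto, Prokhorov and Zaidenberg~\cite{KiPrZa}. For the behaviour of
additive group actions in families of characteristic zero,
compare~\cite{GuMaMi}.

\begin{proposition}
\label{prop:cylinder}
Every del Pezzo degeneration of degree $a \ge 4$ contains a cylinder.
\end{proposition}

Given a finite extension of the fraction field of $V$, we may replace $V$
by a discrete valuation ring of the extension dominating $V$. As $\KK$ is
algebraically closed, this does not change the special fibers of
$V$-schemes. We refer to this as \emph{extending}~$V$. A uniformizer of $V$
is denoted by $\varpi$.

\begin{lemma}
\label{lem:limitaction}
Let $A$ be a finitely generated flat $V$-algebra such that $A$ and
$A/\varpi A$ are integral domains. If the generic fiber of $\Spec\, A$
admits a non-trivial $\GG_a$-action, then so does the special fiber.
\end{lemma}

\begin{proof}
Write the comorphism of the action as $g \mapsto \sum D_j(g)T^j$, where
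$g \in A[\varpi^{-1}]$. Let $g_1, \ldots, g_r$ generate $A$, denote by
$\ord$ the $\varpi$-adic order and set
\[
\lambda \ := \ \min \Bigl( \frac{\ord(D_j(g_i))}{j}; \
j \ge 1, \ D_j(g_i) \ne 0 \Bigr).
\]
Extending $V$ multiplies all orders by the ramification index, so we may
assume $\lambda \in \ZZ$. The rescaled comorphism
$g \mapsto \sum \varpi^{-\lambda j}D_j(g)T^j$ sends the $g_i$, hence all of
$A$, into $A[T]$. By the choice of $\lambda$, it is non-trivial modulo
$\varpi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cylinder}]
After extending $V$, the generic fiber of $\mathcal{X}$ is either
$\PP^1 \times \PP^1$ or the blow up of $\PP^2$ in at most five points of a
smooth conic $Q$. In the first case, there is an effective anticanonical
divisor with complement $\Aff^2$. In the second case, let $T$ be the tangent
line of $Q$ at a further point and $E_i$ the exceptional curves. Then
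\[
-3\K \ \sim \ 4Q + T + \sum E_i
\]
holds for the strict transforms. The complement of this divisor is the
complement of a parabola in $\Aff^2$, which is $\Aff^1 \times \GG_m$.

Thus, some ample invertible sheaf on $\mathcal{X}$ has a section $s$ whose
non-vanishing locus on the generic fiber carries a non-trivial
$\GG_a$-action. Scaling by a power of $\varpi$, we achieve that $s$ is
regular on $\mathcal{X}$ and non-zero on $X$. Lemma~\ref{lem:limitaction},
applied to the affine scheme $\mathcal{X}_s$, yields a non-trivial
$\GG_a$-action on the affine surface $X_s = \Spec\, B$. If $B_0$ denotes the
ring of invariants, then $B_g$ is a polynomial ring in one variable over
$(B_0)_g$ for some non-zero $g \in B_0$; this holds in any
characteristic~\cite[Lemma~2.2]{CrML}. The assertion follows.
\end{proof}

\section{Minimal rulings}
\label{sec:rulings}

In this section, $X$ is a log terminal projective surface of Picard number
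one. A cylinder in $X$ can be arbitrarily complicated, as one sees already
for $X = \PP^2$. We show how to pass to a simple one. This is in the spirit
of the reduction to basic affine rulings by Daigle and Russell~\cite{DaRu}.

\begin{definition}
A \emph{ruling} of $X$ consists of a smooth projective surface $S$, a
birational morphism $\sigma \colon S \to X$ and a $\PP^1$-fibration $\pi$ of
$S$ such that all $\sigma$-exceptional curves lie in fibers of $\pi$, except
for one section $E$. We set $\Gamma := \sigma^{-1}(\sigma(E))$. The ruling
is \emph{minimal} if the Picard number $\varrho(S)$ is minimal among all
rulings of $X$.
\end{definition}

From now on, \emph{exceptional} means $\sigma$-exceptional. Note that
$\Gamma$ is a simple normal crossing tree, as it is contained in the union
of $E$ and finitely many fibers. A curve of $\Gamma$ meeting at least three
others is called a \emph{branch curve}.

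\begin{lemma}
\label{lem:ruling}
If $X$ contains a cylinder, then it admits a ruling. For any ruling, the
base of $\pi$ is $\PP^1$, and every fiber has exactly one non-exceptional
component.
\end{lemma}

\begin{proof}
Let $\Aff^1 \times B \subseteq X$ be a cylinder, where we may take $B$
smooth with smooth completion $\bar B$. Resolving the indeterminacies of
$\PP^1 \times \bar B \dashrightarrow X$ gives $S$, $\sigma$ and $\pi$. The
only curve which can be exceptional without lying in a fiber is the section
$E$ at infinity. It is exceptional, because otherwise a general fiber would
give a curve of self intersection zero on $X$.

For any ruling, $E$ is rational and hence the base is $\PP^1$. There are
$\varrho(S)-2$ exceptional curves inside the fibers, and $\varrho(S)-2$ is
the sum over all fibers of the number of components minus one. Since no
fiber is entirely exceptional, the last assertion follows.
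\end{proof}

\begin{remark}
\label{rem:fibers}
Let $F$ be a reducible fiber of a minimal ruling, $C$ its non-exceptional
component and $F_0$ the component meeting $E$. By minimality, all components
other than $C$ have self intersection at most $-2$. As $F_0$ has
multiplicity one, $F$ can be blown down to $F_0$; see~\cite[Ch.~2]{Mi}.
Since $C$ is the only $(-1)$-curve of $F$, each center of the reverse
sequence of blow ups lies on the curve created just before, and $C$ is
created last.

The first center lies on $F_0 \setminus E$. The second one is the node of
the fiber, as $F_0^2 \le -2$. Follow the sequence as long as the centers are
nodes of the fiber, and let $P$ be the last curve so obtained. We call this
part the \emph{toric stage}: it is toric with respect to a local coordinate
$t$ of the base and a fiber coordinate $z$ which has its pole on $E$ and
vanishes at the first center. The ray of $P$ is generated by some $(l,q)$
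with $l \ge 2$. At this stage the fiber is a chain, in which $P$ has
multiplicity $l$. Removing $P$ leaves two chains of determinant $l$: the
\emph{head}, which contains $F_0$, and the \emph{tail}.

If $C \ne P$, then there follow $d \ge 1$ blow ups with center on $P$, the
first center lying neither on the head nor on the tail. All later centers
are off $P$. We call $F$ \emph{simple} if $C=P$ or if $C$ is the last of
these $d$ curves. If $F$ is simple, then the curves of $\Gamma$ inside $F$
form a chain attached to $E$. Otherwise, $P$ is a branch curve of $\Gamma$,
and it separates $E$ from all other branch curves inside $F$.
\end{remark}

\begin{proposition}
\label{prop:minimal}
For a minimal ruling, $\Gamma$ is a chain or a platonic fork.
\end{proposition}

\begin{proof}
We pass from $S$ to the minimal resolution of $\sigma(E) \in X$ by
contracting $(-1)$-curves of $\Gamma$ one at a time. All intermediate
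divisors have simple normal crossings, so each contracted curve meets at
most two others. If the number of neighbours of a branch curve never drops,
then the branch curves survive and the determinants of the chains attached
to them are preserved. Then the assertion follows from the description of
log terminal singularities in Section~\ref{sec:background}.

Otherwise, let $P$ be the first branch curve whose number of neighbours
drops. Then a connected component $\Delta$ of $\Gamma - P$ contracts to a
smooth point, keeping $P$ smooth, and $\Delta$ contains no branch curve of
$\Gamma$. The only possible $(-1)$-curve of $\Gamma$ is $E$. Hence
$E \subseteq \Delta$, and $P$ is the last curve of the toric stage of a
non-simple fiber $F$. Let $T$ be the tail, $\Delta_0 \subseteq \Delta$ the
head and $N$ the union of the curves of $F$ created after $P$. We construct
a smaller ruling.

Contract $\Delta$ and $N$ to points $y$ and $y'$ of $P \setminus T$, and
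call the resulting smooth rational surface $S_0$. Choose an isomorphism of
the formal neighbourhoods of $y$ and $y'$ in $S_0$ which respects $P$. It
transports the blow ups creating $\Delta$ over $y$ to a sequence
$S_1 \to S_0$ of blow ups over $y'$. Write $\Delta'$, $\Delta_0'$, $E'$ for
the copies of $\Delta$, $\Delta_0$, $E$ on $S_1$. The chain
$\Delta_0' + P + T$ has the same self intersection numbers as $F$ at the end
of its toric stage. So it blows down to a smooth rational curve of self
intersection zero and hence supports a fiber of a $\PP^1$-fibration $\pi'$
of $S_1$. The curve $E'$ is a section of $\pi'$. The other curves of
$\Delta'$ lie in this fiber or are disjoint from it.

Let $S_2$ arise from $S$ by contracting only $\Delta$, and let $S'$ be the
minimal smooth surface dominating $S_1$ and $S_2$ over $S_0$. Both
$S_1 \to S_0$ and $S_2 \to S_0$ begin with the blow up of $y'$. This implies
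\[
\varrho(S') \ < \ \varrho(S).
\]
Consider a curve contracted by $S' \to S_2 \to X$. Either it is contracted
in $S_1$, or its image in $S_1$ belongs to $\Delta' + P + T$, or it stems
from an exceptional curve of $S$ outside $\Gamma \cup F$. In the last case,
its image in $S_1$ is disjoint from $\Delta_0' + P + T$. Thus, each such
curve other than $E'$ lies in a fiber of $\pi'$. As in
Lemma~\ref{lem:ruling}, the curve $E'$ must be contracted in $X$. So $S'$
gives a ruling of $X$, contradicting minimality.
\end{proof}

\begin{lemma}
\label{lem:degree}
Consider a ruling such that $\Gamma - E$ consists of chains attached to $E$,
with determinants $n_1, \ldots, n_s$. Let $\bar E$ be the projection of $E$
to the orthogonal complement of the other exceptional curves, and set
\[
e \ := \ -\bar E^2,
\qquad\qquad
\chi \ := \ 2 - \sum_{i=1}^s \Bigl(1-\frac{1}{n_i}\Bigr).
\]
Then the class $f$ of a fiber satisfies $-\K_X \equiv (e+\chi)\sigma_*f$,
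and we have
\[
\K_X^2 \ = \ \frac{(e+\chi)^2}{e}.
\]
\end{lemma}

\begin{proof}
The pullback of $\sigma_*f$ is $f + \bar E/e$, which has self intersection
$1/e$. Lemma~\ref{lem:adjunction} gives $\K_S \cdot \bar E = e - \chi$.
Together with $\K_S \cdot f = -2$, this shows
$\K_X \cdot \sigma_*f = -(e+\chi)/e$. Now use that $X$ has Picard number one.
\end{proof}

\section{Partial smoothings of fake weighted projective planes}
\label{sec:smoothings}

We construct the surfaces $Z_J$ and show that they are deformations of $Z$.

\begin{construction}
\label{constr:ZJ}
Let $Z$ be a fake weighted projective plane. For any numbering of its rays,
we can choose coordinates $t,z$ of the torus such that
\[
v_0 = (0,1),
\qquad
v_1 = n_1(1,\alpha_1),
\qquad
v_2 = n_2(-1,\alpha_2),
\qquad
e := -\alpha_1-\alpha_2 > 0,
\]
where $n_i \in \ZZ_{>0}$ and $\alpha_i \in \QQ$. Denote by $x_0$ the fixed
point of $\cone(v_1,v_2)$ and by $x_i$ that of $\cone(v_0,v_i)$, where
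$i = 1,2$. Let $J \subseteq \{x_1,x_2\}$ consist of non-Gorenstein
$T$-singularities. For $x_i \in J$, there are $d_i \ge 1$, $l_i \ge 2$ and a
primitive vector $p_i = (\pm l_i,q_i)$ with
\[
v_i \ = \ v_0 + d_il_ip_i,
\qquad
n_i \ = \ d_il_i^2,
\qquad
\alpha_i \ = \ \frac{q_i}{l_i} + \frac{1}{d_il_i^2}.
\]
For $x_i \not\in J$, set $p_i := v_i$.

Take the minimal resolution of the complete toric surface with the ray
generators $v_0,p_1,-v_0,p_2$. Let $P_i$ be the curve of $p_i$ and $E$ that
of $-v_0$. The function $t$ defines a $\PP^1$-fibration with section $E$.
For $x_i \in J$, blow up the point $u_i = 1$ of $P_i$, where
\[
u_1 \ := \ z^{l_1}t^{-q_1},
\qquad\qquad
u_2 \ := \ z^{l_2}t^{q_2},
\]
and then $d_i-1$ further times the intersection of $P_i$ with the newest
curve. Call the last curve $C_i$. For $x_i \not\in J$, set $C_i := P_i$. The
surface $Z_J$ is obtained by contracting $E$ and all components of the
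fibers over $0$ and $\infty$ except $C_1$ and $C_2$.
\end{construction}

\begin{proposition}
\label{prop:ZJ}
The surface $Z_J$ exists and is a log del Pezzo surface of Picard number one
with $\K_{Z_J}^2 = \K_Z^2$. Moreover, the following statements hold.
\begin{enumerate}
\item
The singularities of $Z_J$ are those of $Z$, with each $x_i \in J$ replaced
by an $A_{d_i-1}$-singularity.
\item
There is a flat projective family over $\Aff^1$ with $\QQ$-factorial total
space, fiber $Z$ over $0$ and all other closed fibers isomorphic to $Z_J$.
\item
The tangent sheaf of $Z_J$ has vanishing second cohomology.
\end{enumerate}
\end{proposition}

Let $\nu_1$, $\nu_2$ be the valuations of $\KK(t,z)$ given by $C_1$, $C_2$,
scaled such that $\nu_1(t) = \nu_2(t^{-1}) = 1$.

\begin{lemma}
\label{lem:basis}
For $i=1,2$, there are monic polynomials $g_k \in \KK[t^{\pm 1}][z]$ of
degree $k = 0,1,2,\ldots$ such that, for all $c_k \in \KK(t)$,
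\[
\nu_i \Bigl( \sum c_kg_k \Bigr) \ = \ \min \, \nu_i(c_kg_k),
\qquad\qquad
\lfloor \nu_i(g_k) \rfloor \ = \ \lfloor k\alpha_i \rfloor.
\]
\end{lemma}

\begin{proof}
By symmetry, we may take $i=1$, and we drop the index. For
$x_1 \not\in J$, set $g_k := z^k$. Otherwise, write $k = r + ls$ with
$0 \le r < l$ and set
\[
g_k \ := \ z^r(z^l-t^q)^s.
\]
Let $y$ be a character vanishing to order one along $P$. Then $y$ and $u-1$
are local coordinates at the first center, and $\ord_C$ is the monomial
valuation with weights $d$ and $1$ in these. For $c_k \ne 0$, the term
$c_kg_k$ is a unit times
\[
y^{l\nu(c_k)+qk}(u-1)^s.
\]
As $q$ and $l$ are coprime, these monomials are pairwise distinct. This
gives the first identity. The second one follows from
\[
\nu(g_k) \ = \ \frac{kq}{l} + \frac{s}{dl} \ \in \ \frac{1}{dl}\ZZ,
\qquad\qquad
0 \ \le \ k\alpha - \nu(g_k) \ = \ \frac{r}{dl^2} \ < \ \frac{1}{dl}.
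\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ZJ}]
Let $x_i \in J$. The unimodular shear fixing $p_i$ and sending $v_0$ to
$v_i$ turns our regular subdivision of $\cone(p_i,v_0)$ into one of
$\cone(p_i,v_i)$. Together with the subdivision of $\cone(-v_0,p_i)$, this
resolves $\cone(-v_0,v_i)$. In this process $P_i^2$ drops by $d_i$, and the
other self intersection numbers are kept. The $d_i$ blow ups of the
construction have the same effect. Hence, the connected component through
$E$ of the curves to be contracted is a chain with the same self
intersection numbers as in a toric resolution of $x_0 \in Z$.

The remaining components are the chains resolving the $x_i \not\in J$ and,
for $x_i \in J$, a chain of $d_i-1$ curves of self intersection $-2$. Thus
$Z_J$ exists, has Picard number one and satisfies~(i).
Lemma~\ref{lem:degree} applies to $Z$ and $Z_J$ with the same numbers $e$
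and $\chi = 1/n_1+1/n_2$. So $-\K_{Z_J}$ is ample and the degrees coincide.

We prove~(ii). The image in $Z_J$ of the fiber over $\infty$ is an ample
divisor, with section ring
\[
R \ = \ \bigoplus_{j \ge 0} R_j,
\qquad
R_j \ = \ \{g \in \KK[t^{\pm 1}][z]; \ \nu_1(g) \ge 0, \ \nu_2(g) \ge -j\}.
\]
Filter $R$ by the degree in $z$. The elements of $R_j$ of degree at most $k$
are the global sections of a locally free sheaf $\mathcal{A}_{j,k}$ on
$\PP^1$, defined by the condition on $\nu_1$ at $0$ and that on $\nu_2$ at
$\infty$. By Lemma~\ref{lem:basis}, taking leading coefficients gives
\[
\mathcal{A}_{j,k} / \mathcal{A}_{j,k-1}
\ \cong \
\OO_{\PP^1}\bigl( \lfloor k\alpha_1 \rfloor \cdot [0]
+ (j + \lfloor k\alpha_2 \rfloor) \cdot [\infty] \bigr).
\]
The degree of this sheaf is greater than $j-ke-2$ and at most $j-ke$. If it
has a non-zero section, then all preceding quotients have degree at least
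$-1$. Hence $H^1(\PP^1,\mathcal{A}_{j,k-1})$ vanishes and the section lifts.
Therefore, the associated graded ring of $R$ does not depend on $J$ and
equals the section ring of $Z$.

Consequently, the Rees algebra of the filtration is finitely generated, and
its homogeneous spectrum with respect to $j$ is the desired family
$\mathcal{Y} \to \Aff^1$. As $\mathcal{Y}$ is normal and $Z$ is a principal
prime divisor, the divisor class group of $\mathcal{Y}$ equals that of $Z_J$.
It is of rank one and contains a relatively ample Cartier class. So
$\mathcal{Y}$ is $\QQ$-factorial.

We prove~(iii). The torus action provides a subsheaf $\OO_Z^2$ of the
tangent sheaf $\mathcal{T}_Z$ with quotient supported on curves. Thus,
$H^2(Z,\mathcal{T}_Z) = 0$. The relative tangent sheaf of $\mathcal{Y}$ is
flat over $\Aff^1$, and on each fiber it agrees with the tangent sheaf off
finitely many points. The assertion follows by semicontinuity.
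\end{proof}

\section{Proof of Theorems~\ref{thm:plane}, \ref{thm:delpezzo}
and~\ref{thm:cylindrical}}
\label{sec:proofs}

In the following two propositions, $X$ is a log del Pezzo surface of Picard
number one and integral degree $a = \K_X^2 \ge 4$, equipped with a minimal
ruling. By Proposition~\ref{prop:minimal}, they cover all possibilities for
$\Gamma$.

\begin{proposition}
\label{prop:simple}
If $\Gamma$ has no branch curve inside a fiber, then $X \cong Z_J$ for a
fake weighted projective plane $Z$ of degree $a$.
\end{proposition}

\begin{proof}
All reducible fibers are simple and Lemma~\ref{lem:degree} applies. Suppose
that $\Gamma$ is a platonic fork with center $E$. Then $\chi^{-1}$ is one of
the integers $n$, $6$, $12$, $30$. With $u := e/\chi$, we obtain
\[
u + 2 + u^{-1} \ = \ a \chi^{-1} \ \in \ \ZZ.
\]
As $u$ is a positive rational number, this forces $u=1$ and
$a = 4\chi \le 2$, a contradiction. So there are at most two reducible
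fibers, and we place them over $t = 0$ and $t = \infty$.

Blow them down to their components meeting $E$. We arrive at a Hirzebruch
surface in which $E$ has negative self intersection. The complement of $E$
is a line bundle of positive degree over $\PP^1$. It has a section through
the first centers of the reducible fibers. Take this section as $z=0$. Then
the toric stages of both fibers are toric with respect to $t,z$.

For $i = 1,2$, let $p_i = (\pm l_i,q_i)$ be the ray generator of the last
curve $P_i$ of the toric stage; if the fiber is irreducible, let $P_i$ be
the fiber itself. If $d_i \ge 1$ further blow ups follow, set
$v_i := v_0 + d_il_ip_i$, where $v_0 = (0,1)$. Otherwise, set $v_i := p_i$.
The $v_i$ are primitive, and we write $v_i = n_i(\pm 1,\alpha_i)$. The shear
argument from the proof of Proposition~\ref{prop:ZJ} shows that $\bar E^2$
equals the self intersection of the curve of $-v_0$ on the toric surface
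with the ray generators $v_0,v_1,-v_0,v_2$. Thus,
\[
\frac{q_1}{l_1} + \frac{q_2}{l_2}
\ \le \ \alpha_1 + \alpha_2 \ = \ \bar E^2 \ < \ 0.
\]
Hence, $v_0,v_1,v_2$ define a fake weighted projective plane $Z$, and the
characters $u_1,u_2$ of Construction~\ref{constr:ZJ} are independent. So a
torus translation moves the first non-toric centers to the points $u_i=1$.
This shows $X \cong Z_J$, and $\K_Z^2 = a$ holds by
Proposition~\ref{prop:ZJ}.
\end{proof}

\begin{proposition}
\label{prop:fork}
If $\Gamma$ is a platonic fork with center inside a fiber, then $a=4$, and
the only singularity of $X$ is a rational double point of type $D_5$.
\end{proposition}

We fix the notation for this case. The center $P$ is the last curve of the
toric stage of a non-simple fiber $F$. Let $n_1$ be the determinant of the
chain of $\Gamma - P$ containing $E$, let $n_2 = l$ be that of the tail and
$n_3$ that of the third chain. Besides $F$, there is at most one reducible
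fiber. Let $c \ge 2$ be the determinant of the part of $\Gamma$ inside that
fiber, and put $c := 1$ if there is none. With the projection $\bar P$ of
$P$ to the orthogonal complement of the other exceptional curves and $d$ as
in Remark~\ref{rem:fibers}, set
\[
\chi_0 := \frac{1}{n_1} + \frac{1}{n_2},
\qquad
\chi := \chi_0 + \frac{1}{n_3} - 1,
\qquad
g := n_1n_2n_3\chi,
\]
\[
e := -\bar P^2,
\qquad
u := \frac{e}{\chi},
\qquad
h := \frac{c}{n_1n_2},
\qquad
m := dn_3 - n_3^-.
\]
For the four types of platonic triples, $\chi^{-1}$ equals $n,6,12,30$ and
$g$ equals $4,3,2,1$. The first formula of Lemma~\ref{lem:adjunction} shows
that $u$ is a positive integer. Moreover, $m$ and $n_3$ are coprime.

\begin{lemma}
\label{lem:forkdegree}
In the above notation, we have $n_1n_2m = n_3c + gu$ and
\[
a
\ = \
\frac{(\chi_0e + \chi h)^2}{eh(e+h)}
\ = \
\frac{g\,(m+(n_3-1)u)^2}{n_3^2\,c\,u\,m}.
\]
If $n_1=n_2=2$, then $h$ is an integer.
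\end{lemma}

\begin{proof}
Let $S_1$ arise from $S$ by contracting the curves of $F$ created after $P$.
Let $\Theta$ consist of the remaining exceptional curves other than $P$, and
let $H$ be the projection of $P \subseteq S_1$ to the orthogonal complement
of $\Theta$.

The curve $E$ divides its chain in $\Theta$ into parts of determinants $l$
and $c$. Thus, the projection of $E$ to the orthogonal complement of
$\Theta - E$ has self intersection $-n_1/(lc)$. As in
Lemma~\ref{lem:degree}, the projection of the fiber class to the orthogonal
complement of $\Theta$ has self intersection $lc/n_1$. This projection
equals $lH$, and we conclude $H^2 = h$. Lemma~\ref{lem:adjunction} shows
$h \in \ZZ$ for $n_1=n_2=2$. Applied on $S_1$ and on $S$, it also gives
\[
e+h \ = \ d - \frac{n_3^-}{n_3} \ = \ \frac{m}{n_3}.
\]
Multiplying by $n_1n_2n_3$ yields the first identity.

Denote the pullback of $H$ to $S$ again by $H$. It is orthogonal to all
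exceptional curves except $P$, and we have
\[
H \cdot \bar P = h,
\qquad
(\K_S+P) \cdot H = -\chi_0,
\qquad
(\K_S+P) \cdot \bar P = -\chi.
\]
The class $L := eH + h \bar P$ is orthogonal to all exceptional curves and
satisfies
\[
L^2 \ = \ eh(e+h),
\qquad\qquad
\K_S \cdot L \ = \ -\chi_0e - \chi h.
\]
Since $a = (\K_S \cdot L)^2/L^2$, we obtain the first expression for $a$.
For the second one, insert $e = \chi u$ and
$\chi_0u+h = (m+(n_3-1)u)/n_3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fork}]
We go through the possible triples $(n_1,n_2,n_3)$, using
Lemma~\ref{lem:forkdegree}.

\medskip
\noindent
\emph{Case 1}: $n_1=n_2=2$. Then $u$ and $h$ are positive integers,
$\chi_0=1$ and $\chi = 1/n_3$. This case is excluded by
\[
a \ = \ \frac{(u+h)^2}{uh(u+n_3h)} \ < \ \frac{u+h}{uh} \ \le \ 2.
\]

\medskip
\noindent
\emph{Case 2}: the triple is a permutation of $(2,3,3)$, $(2,3,4)$ or
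$(2,3,5)$. The Cauchy--Schwarz inequality gives
\[
4 \ \le \ a \ \le \ \frac{\chi_0^2}{h} + \frac{\chi^2}{e}
\ = \ \frac{(n_1+n_2)^2}{n_1n_2c} + \frac{\chi}{u}
\ \le \ \frac{49}{10c} + \frac{1}{6}.
\]
Hence $c=1$ and $n_1n_2m = n_3+gu$. As $m$ is coprime to $n_3$, it is
coprime to $u$. Integrality of $a$ then forces $u$ to divide $g$. Running
through the divisors of $g \le 3$, we are left with
$\{n_1,n_2\} = \{2,3\}$ and the following constellations:

\medskip

\begin{center}
\begin{tabular}{c|c|c|c|c}
$(n_3,u,m)$ & $(3,1,1)$ & $(3,3,2)$ & $(4,1,1)$ & $(5,1,1)$
\\ \hline
$a$ & $3$ & $32/9$ & $2$ & $1$
\end{tabular}
\end{center}

\medskip

\noindent
None of them satisfies $a \ge 4$.

\medskip
\noindent
\emph{Case 3}: $n_3=2$ and $\{n_1,n_2\} = \{2,n\}$ with $n \ge 3$. Here
$g=4$ and $ac = (m+u)^2/(mu)$. Since this is an integer, we have $m=u$ and
$ac=4$. Thus, $a=4$ and $c=1$. Now $2nm = 2+4m$ implies $n=3$ and $m=u=1$.

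By Lemma~\ref{lem:adjunction}, the discrepancy of $P$ is $\chi/e-1 = 0$. The
curve $P$ survives on the minimal resolution, where the discrepancies over a
given point are either all zero or all negative. Hence, $\sigma(E)$ is a
rational double point with triple $(2,2,3)$, which is of type $D_5$.

Finally, $c=1$ says that $F$ is the only reducible fiber. From $n_3=2$ and
$m=1$ we infer that $d=1$ and that the third chain consists of the single
$(-2)$-curve created after $P$. The next curve of $F$ meets this one. So it
is not exceptional and therefore is the last curve of $F$. Thus, all
exceptional curves belong to $\Gamma$, and $X$ has no further singularity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cylindrical}]
By Lemma~\ref{lem:ruling}, there is a minimal ruling of $X$. Combine
Propositions~\ref{prop:minimal}, \ref{prop:simple} and~\ref{prop:fork} with
Theorem~\ref{thm:fwpp}.
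\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delpezzo}]
Let $X$ be a log terminal del Pezzo degeneration of Picard number one and
degree $a \ge 4$. Take an ample invertible sheaf on $\mathcal{X}$ extending
the $r$-th multiple of the anticanonical class, and let $L$ be its
restriction to $X$. Comparing the Hilbert polynomials of the two fibers, we
obtain
\[
L^2 \ = \ r^2a,
\qquad\qquad
\K_X \cdot L \ = \ -ra.
\]
Hence $-r\K_X \equiv L$, and $X$ is a log del Pezzo surface with
$\K_X^2 = a$. By Proposition~\ref{prop:cylinder} and
Theorem~\ref{thm:cylindrical}, it belongs to the list.

For the converse, we use a result of Lee and
Nakayama~\cite[Sec.~5]{LeNa}. Let $X$ be a normal projective surface with at
most toric $T$-singularities and
$H^2(X,\mathcal{T}_X) = H^2(X,\OO_X) = 0$. Then $X$ is the special fiber of
a flat projective family with smooth generic fiber and $\QQ$-Cartier
canonical divisor over $\KK[[\tau]]$ and, in positive characteristic, over
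the Witt vectors. By Theorem~\ref{thm:fwpp} and Proposition~\ref{prop:ZJ},
this applies to the $Z_J$ of the list. Ampleness and self intersection of
the anticanonical class pass to the generic fiber, which thus is a del Pezzo
surface of degree $a$. A quartic del Pezzo surface with rational double
points is an intersection of two quadrics in $\PP^4$, see~\cite{HiWa}, and
is smoothed by perturbing the equations. If its only singularity is of type
$D_5$, then its Picard number is $6-5=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
We may assume $V$ complete. The third power of any ample invertible sheaf on
$\mathcal{X}$ extends a multiple of $-\K_{\PP^2}$. So $X$ is a del Pezzo
degeneration of degree nine. As above, $\K_X$ is negative on an ample class,
and hence $H^2(X,\OO_X) = 0$. Thus, every invertible sheaf on $X$ lifts to
all infinitesimal neighbourhoods and, by Grothendieck's existence theorem,
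to $\mathcal{X}$. As $X$ is a principal prime divisor, the Picard group of
$\mathcal{X}$ embeds into that of $\PP^2$. So $X$ has Picard number one and
Theorem~\ref{thm:delpezzo} applies.
\end{proof}

\section{Examples and observations}

We carry out Construction~\ref{constr:ZJ} for two Markov triples and then
look at small degrees. A chain is recorded by its negative self intersection
numbers.

\begin{example}
The plane $Z = \PP(1,4,25)$ has the ray generators
\[
v_0 = (0,1), \qquad v_1 = (4,3) = v_0 + 2 \cdot (2,1), \qquad v_2 = (-1,-7).
\]
For $J = \{x_1\}$, we have $E^2=-7$, and the toric fiber over $0$ is
$[2,1,2]$. Blowing up a general point of its middle curve leads to
$\Gamma = [7,2,2,2]$. Thus, $Z_J$ is a degeneration of $\PP^2$ whose only
singularity is of type $\frac{1}{25}(1,4)$.
\end{example}

\begin{example}
For $Z = \PP(4,25,841)$, keep $v_0$ and $v_1$ and take
\[
v_2 \ = \ (-25,-229) \ = \ v_0 + 5 \cdot (-5,-46).
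\]
For $J = \{x_1,x_2\}$, we have $E^2=-10$, and the toric fibers are $[2,1,2]$
and $[2,2,2,2,1,5]$. One blow up in each of them gives
\[
\Gamma \ = \ [2,2,2,10,2,2,2,2,2,5].
\]
The only singularity of $Z_J$ has Gorenstein index $29$. The surface is a
degeneration of $\PP^2$ in every characteristic, including $29$.
\end{example}

\begin{example}
\label{ex:char2}
Let $\KK$ be of characteristic two and consider the following surface,
compare~\cite[Sec.~9]{KeMK}:
\[
X \ = \ V\bigl(T_3^2 + T_0T_1T_2(T_0+T_1+T_2)\bigr)
\ \subseteq \ \PP(1,1,1,2).
\]
Perturbing the equation shows that $X$ is a del Pezzo degeneration of degree
two. Its singularities are seven $A_1$-points, lying over the points of
$\PP^2(\mathbb{F}_2)$. So its Picard number is $8-7=1$. In characteristic
zero, a log del Pezzo surface of Picard number one has at most four singular
points~\cite{Be}. Thus, the list of~\cite{HaPro} is incomplete for degree two
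in characteristic two. We do not know whether it is complete for degree
three in all characteristics.
\end{example}

\end{document}
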